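\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{algpseudocode}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\eps}{\varepsilon}

\title{Quasipolynomial-Time Identity Testing for General Noncommutative Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
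  We give a deterministic quasipolynomial-time black-box identity test
  for \emph{general} noncommutative arithmetic circuits of polynomial
  degree. Given $n$, $d$ and $s$, we construct one tuple of integer
  matrices of dimension $2^{O(\log^9(nds))}$, in time polynomial in this
  dimension. Over every field, every nonzero polynomial in
  $\F\{x_1,\ldots,x_n\}$ of degree at most $d$ that has a circuit of
  size $s$ is nonzero at this tuple.

  The running time does not depend on the number of monomials, in
  contrast to the test of Arvind, Mukhopadhyay and Srinivasan. Nor is
  the shape of the circuit restricted, in contrast to the known tests
  for branching programs and for circuits with few parse trees.

  The test composes logarithmically many automata, each of which halves
  the least degree of a monomial. We show that if an automaton fails to
  do so, the circuit can be made to approximate a weighted copy
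  polynomial $\sum_w\beta_w\,ww$. We rule this out using the recent
  Euclidean pricing theorem for tensors.
\end{abstract}

\section{Introduction}\label{intro}

In noncommutative polynomial identity testing we are given a circuit of
size $s$ for a polynomial $f\in\F\{x_1,\ldots,x_n\}$ of degree at most
$d$, and must decide whether $f\equiv0$. In the black-box version we may
only evaluate $f$ on matrices, at a cost polynomial in their dimension.
Bogdanov and Wee \cite{BW05} solved the problem in randomized time
$\poly(n,d,s)$. Arvind, Mukhopadhyay and Srinivasan \cite{AMS08} used
finite automata to give a deterministic test, and an interpolation
algorithm, running in time $\poly(n,d,s,t)$, where $t$ is the number of
monomials of $f$. A small circuit can have $t=n^d$. They identified
general circuits of small degree as the main target, and showed that a
polynomial-time test for these would imply circuit lower bounds.

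Later work has covered larger classes. For algebraic branching programs
(ABPs), Raz and Shpilka \cite{RS05} had already given a polynomial-time
white-box test, and Forbes and Shpilka \cite{FS13} gave a
quasipolynomial-time black-box test. Saptharishi and Tengse \cite{ST17}
obtained quasipolynomial hitting sets for circuits with a constant
number of parse tree shapes. For sparse polynomials of exponential
degree there is a randomized test \cite{AJMR19} and, in characteristic
zero, a single hitting point \cite{LM26}. Hitting points of polynomial
dimension were found this year for formulas and ABPs
\cite{OAIzero,OAIpos,BLM26,Lu26}. None of these results gives a
deterministic subexponential test for general circuits, which can be
exponentially smaller than ABPs \cite{N91}.

The situation for lower bounds has also changed. Using the Euclidean
pricing theorem of OpenAI \cite{OAIprice}, exponential lower bounds for
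noncommutative circuits were proved by Liu \cite{Liu26}, by Sra (see
\cite{Raz26}) and by Raz \cite{Raz26}. They cannot be used in the
generator of Kabanets and Impagliazzo \cite{KI04}, whose analysis needs
hardness against \emph{commutative} circuits. The best commutative lower
bounds, as reported in \cite{Raz26}, are of the form
$m^{\Omega(\log m/(\log\log m)^2)}$ in $m$ variables. A bound of this
strength requires a seed of length $2^{\Omega(\sqrt{\log s})}$ in that
generator, and the resulting time is exponential in the seed length. To
our knowledge, no quasipolynomial-time deterministic test for general
noncommutative circuits was known, even in the white-box setting.

In this paper we give such a test (Theorem~\ref{main}). It works over
every field and makes a single query, on integer matrices of dimension
\[
  N=2^{O(L^7\log s+L^9)},\qquad\mbox{where } L=O(\log(d\log n)).
\]
Thus the dependence on $t$ in \cite{AMS08} is removed, at the price of
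quasipolynomial time. The test also lets us list the monomials of $f$
with quasipolynomial delay, however many there are.

We now outline the proof. A homogeneous polynomial of degree $e$ in two
noncommuting variables is the same thing as a multilinear polynomial in
$e$ commuting variables. We shift these variables by a generic
\emph{periodic} vector of polylogarithmic period. Our main lemma says
that, if the circuit is small, the shifted polynomial has a monomial
with only $O(e/\log e)$ variables. An automaton can write down the
indices of these variables in binary. The result is again a
noncommutative polynomial with a small circuit, and it has a monomial of
degree at most $e/2$. We repeat until a nonzero constant term appears.

Automata are turned into matrix substitutions as in \cite{AMS08}.
Seeking a monomial of small support after a shift is an idea of Agrawal,
Saha and Saxena \cite{ASS13}, and binary recoding of variables is used
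in \cite{CILM18}. Our plan for the main lemma, to degenerate any
counterexample to a fixed hard polynomial, is in the spirit of Andrews
and Forbes \cite{AF22}. Carrying it out takes two new steps. The first
(Section~\ref{lower}) extends Raz's lower bound for the copy polynomial
$\sum_w ww$ to arbitrary nonzero coefficients. The second
(Section~\ref{crossing}) is a combinatorial theorem that locates such a
polynomial in the support of a counterexample.

\section{Noncommutative Polynomial Identity Testing}\label{pit}

In this section we describe the test and prove it correct, assuming the
main lemma (Lemma~\ref{conc}). That lemma is proved in
Sections~\ref{lower}--\ref{concproof}.

\subsection{Preliminaries}

We write $\F\{x_1,\ldots,x_n\}$ for the ring of polynomials in
noncommuting variables over a field $\F$. The input gates of a
\emph{circuit} are labeled by variables or scalars. Its other gates are
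sums and ordered products of fan-in two. Its \emph{size} is the number
of gates. Running times count operations in $\F$ at unit cost.
Logarithms are to base two, and $[e]=\{1,\ldots,e\}$.

Most of our work is with two variables $x_0,x_1$. For a string
$z\in\{0,1\}^e$ we put $x_z=x_{z_1}\cdots x_{z_e}$, and $[x_z]f$ denotes
the coefficient of $x_z$ in $f$. The elements of $[e]$ are called
\emph{positions}.

\subsection{The output of a circuit on a substitution automaton}

A \emph{substitution automaton} is a nondeterministic finite automaton
in which each transition reads one variable and outputs a noncommutative
polynomial. Let $M_i(a,b)$ be the sum of the outputs of the transitions
from state $a$ to state $b$ that read $x_i$. Write $f(M)$ for the matrix
obtained by substituting $M_i$ for $x_i$ in $f$. Its $(a,b)$ entry is a
sum over all monomials of $f$ and all runs from $a$ to $b$ on that
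monomial. Each run contributes the coefficient of the monomial times the
ordered product of the outputs along the run.

\begin{lemma}\label{subst}
  Suppose $f$ has a circuit of size $s$, the $M_i$ are $q\times q$
  matrices, and each of their entries has a circuit of size at most $p$.
  Then each entry of $f(M)$ has a circuit of size at most $2pq^3s$.
\end{lemma}

\begin{proof}
  Simulate the circuit on matrices. An input gate costs at most $pq^2$
  gates, a sum costs $q^2$, and a product costs fewer than $2q^3$.
\end{proof}

\subsection{Construction of the automata}\label{construction}

Throughout the paper $c=2^{16}$. For integers $\kappa\ge4$ and $L\ge1$,
put
\begin{equation}\label{kdef}
  k=7\cdot2^{19}c^4\,\kappa L^5 .
\end{equation}
The \emph{color} $\chi(j)$ of a position $j$ is the element of $[k]$
congruent to $j$ modulo $k$. Let $v_1,\ldots,v_k$ be commuting
indeterminates, one for each color.

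For $f\in\F\{x_0,x_1\}$ and $e\ge0$, we record the homogeneous part of
degree $e$ in the commutative multilinear polynomial
\[
  P(\xi_1,\ldots,\xi_e)=\sum_{z\in\{0,1\}^e}\bigl([x_z]f\bigr)
  \prod_{j:\,z_j=1}\xi_j .
\]
The \emph{shifted coefficients} $\alpha_S\in\F[v_1,\ldots,v_k]$ of this
homogeneous part are defined by
\begin{equation}\label{shift}
  P(v_{\chi(1)}+u_1,\ldots,v_{\chi(e)}+u_e)
  =\sum_{S\subseteq[e]}\alpha_S\prod_{j\in S}u_j .
\end{equation}

\begin{lemma}[Main lemma]\label{conc}
  Let $\F$ be any field and let $f\in\F\{x_0,x_1\}$ have a circuit of
  size $s$, where $2^{3L}s\le2^\kappa$. If $e<2^L$ and the homogeneous
  part of $f$ of degree $e$ is nonzero, then $\alpha_S\neq0$ for some
  $S$ with $|S|\le e/(2L)$.
\end{lemma}

For $0<j<2^L$, let $\langle j\rangle$ be the monomial $x_z$, where $z$
is the $L$-bit binary numeral for $j$. The \emph{halving automaton} has
states $0,1,\ldots,2^L-1$ and only moves from $j-1$ to $j$. On this move
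it outputs $1$ if it reads $x_0$, and $v_{\chi(j)}+\langle j\rangle$ if
it reads $x_1$. Let $M_0,M_1$ be its matrices.

\begin{corollary}\label{halve}
  Under the hypotheses of Lemma~\ref{conc}, let $f'$ be the $(0,e)$
  entry of $f(M_0,M_1)$. Then $f'$ has a nonzero homogeneous part of
  degree at most $e/2$, and it has a circuit of size at most $2^{6L}s$
  over $\F(v_1,\ldots,v_k)$.
\end{corollary}

\begin{proof}
  Only monomials of degree $e$ lead from state $0$ to state $e$.
  Expanding the outputs gives
  \begin{equation}\label{fprime}
    f'=\sum_{S=\{j_1<\cdots<j_m\}\subseteq[e]}
    \alpha_S\,\langle j_1\rangle\cdots\langle j_m\rangle .
  \end{equation}
  Different sets give different monomials, and the monomial of $S$ has
  degree $L|S|$. So the first assertion follows from Lemma~\ref{conc}.
  The second follows from Lemma~\ref{subst} with $q=2^L$ and $p=2L+1$,
  since $4L+2\le2^{3L}$.
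\end{proof}

\subsection{The identity testing algorithm}\label{algo}

Let $n\ge2$ and $d,s\ge1$. Put $\ell=\lceil\log n\rceil$, and fix
distinct monomials $w_1,\ldots,w_n$ of degree $\ell$ in $x_0,x_1$. We
set
\begin{equation}\label{params}
  L=\lceil\log(d\ell+1)\rceil,\qquad
  \kappa=\lceil\log(4\ell s)\rceil+6L^2,
\end{equation}
and take $k$ from (\ref{kdef}). We use $L$ copies of the halving
automaton. The $i$th copy has its own $k$ indeterminates $v^{(i)}$, and
its matrices are $M_0^{(i)},M_1^{(i)}$.

Let $\mathcal R$ be the ring of integer polynomials in these $kL$
indeterminates, modulo the $2^L$th power of each of them. It has a basis
of $2^{kL^2}$ monomials. In this basis, multiplication by an
indeterminate is a $0$-$1$ matrix with at most one nonzero entry in each
row, and these matrices commute. In Algorithm~1,
$M_b^{(i)}(Z_0,Z_1)$ is the block matrix obtained by evaluating each
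entry of $M_b^{(i)}$ at $(Z_0,Z_1)$.

\begin{algorithm}
\caption{The identity test}
\begin{algorithmic}[1]
\Procedure{Test}{$f,n,d,s$}
  \State Let $Z_0$ and $Z_1$ be the $1\times1$ zero matrix.
  \For{$i=L,L-1,\ldots,1$}
    \State $(Z_0,Z_1)\leftarrow
      \bigl(M_0^{(i)}(Z_0,Z_1),\,M_1^{(i)}(Z_0,Z_1)\bigr)$.
  \EndFor
  \State Replace each entry of $Z_0,Z_1$ by its multiplication matrix
    on $\mathcal R$.
  \State $A_j\leftarrow w_j(Z_0,Z_1)$ for $j=1,\ldots,n$.
  \State Report $f\equiv0$ if and only if $f(A_1,\ldots,A_n)=0$.
\EndProcedure
\end{algorithmic}
\end{algorithm}

We now prove correctness. Suppose $f$ has a circuit of size $s$ and a
monomial of degree at most $d$ with nonzero coefficient. The
substitution $x_j\mapsto w_j$ is injective on monomials. Hence
$f_0=f(w_1,\ldots,w_n)$ has a nonzero homogeneous part of some degree
$e_0\le d\ell<2^L$. It has a circuit of size at most $4\ell s$.

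For $i=1,\ldots,L$, let $f_i$ be the $(0,e_{i-1})$ entry of
$f_{i-1}(M_0^{(i)},M_1^{(i)})$. We apply Corollary~\ref{halve} to
$f_{i-1}$ over the field $\F(v^{(1)},\ldots,v^{(i-1)})$. Inductively,
$f_i$ has a circuit of size at most $2^{6Li}\cdot4\ell s$ and a nonzero
homogeneous part of some degree $e_i\le e_{i-1}/2$. The size hypothesis
holds at each step, because
$2^{3L}\cdot2^{6L(L-1)}\cdot4\ell s\le2^\kappa$. Since $e_0<2^L$, we get
$e_L=0$. That is, the constant term $\theta$ of $f_L$ is nonzero.

By (\ref{shift}) and (\ref{fprime}), each coefficient of $f_i$ is a
linear combination of coefficients of $f_{i-1}$, with multipliers that
are monomials in $v^{(i)}$ of degree at most $e_{i-1}$. So $\theta$ is a
polynomial over $\F$ of degree less than $2^L$ in each indeterminate.
Therefore $\theta$ is nonzero in $\F\otimes\mathcal R$, and its
multiplication matrix is nonzero.

Evaluating at matrices is a ring homomorphism. Thus, for any $Z_0,Z_1$,
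the matrix $f_i(Z_0,Z_1)$ is a block of
$f_{i-1}(M_0^{(i)}(Z_0,Z_1),M_1^{(i)}(Z_0,Z_1))$. It follows that, at
the end of the loop, $\theta=f_L(0,0)$ is an entry of $f_0(Z_0,Z_1)$.
Hence $f(A_1,\ldots,A_n)\ne0$.

The matrices $A_j$ have dimension
$N=2^{L^2}\cdot2^{kL^2}=2^{O(\kappa L^7)}$, and their entries are
nonnegative integers. If the row sums of $Z_0,Z_1$ are at most $a\ge2$
when the indeterminates are set to $1$, then after one more iteration
they are at most $1+a^L\le a^{L+1}$. So all entries have
$O(\ell(L+1)^L)=O(N)$ bits, and the construction takes $\poly(n,N)$ bit
operations. Since $\kappa=O(\log s+L^2)$, we obtain our main result.

\begin{theorem}\label{main}
  Let $n\ge2$, $d,s\ge1$ and
  $L=\lceil\log(d\lceil\log n\rceil+1)\rceil$. In deterministic time
  $\poly(n,N)$ one can construct integer matrices $A_1,\ldots,A_n$ of
  dimension
  \[
    N=2^{O(L^7\log s+L^9)}
  \]
  with the following property. For every field $\F$ and every nonzero
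  $f\in\F\{x_1,\ldots,x_n\}$ of degree at most $d$ that has a circuit of
  size at most $s$, we have $f(A_1,\ldots,A_n)\ne0$. In particular,
  noncommutative circuits have a deterministic black-box identity test
  running in time $2^{O(\log^9(nds))}$.
\end{theorem}

\begin{remark}
  No bound on the degrees of intermediate gates was used. On the other
  hand, we do not reach polynomial time. For polynomially many
  monomials, or for small ABPs, the specialized tests cited in
  Section~\ref{intro} remain faster. We have not optimized the exponents
  or the constants.
\end{remark}

\subsection{Interpolation of noncommutative polynomials}

Theorem~\ref{main} can replace the sparse test in the prefix search of
\cite[Section 2.5]{AMS08}. For a monomial $w$ of degree at most $d$, let
$f_w$ be the polynomial whose coefficient at each monomial $w'$ is the
coefficient of $ww'$ in $f$. Consider the automaton with $\deg w+1$
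states that first reads $w$, with output $1$, and then copies its input.
The polynomial $f_w$ is an entry of the output of $f$ on this automaton.
By Lemma~\ref{subst} it has a circuit of size at most $2(d+1)^3s$.

One query to $f$ therefore decides whether $f_w\equiv0$. A second query
gives $f_w(0,\ldots,0)$, which is the coefficient of $w$ in $f$. We
search the prefixes $w$ with $f_w\not\equiv0$ depth first. This makes
$O(nd)$ queries per monomial found, and gives the following.

\begin{theorem}
  Given black-box access to a polynomial $f\in\F\{x_1,\ldots,x_n\}$ of
  degree at most $d$ with a circuit of size at most $s$, one can
  deterministically list its monomials and their coefficients in
  lexicographic order, in time $2^{O(\log^9(nds))}$ per monomial.
\end{theorem}

\section{Circuit lower bounds for weighted copy polynomials}\label{lower}

A \emph{weighted copy polynomial} of degree $2r$ is a polynomial
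\[
  \sum_{z\in\{0,1\}^r}\beta_z\,x_zx_z,\qquad
  \beta_z\neq0\mbox{ for all }z .
\]
Raz \cite{Raz26} proved an exponential lower bound when all $\beta_z=1$.
In our application we have no control over the weights, and the
polynomial arises only as a limit. We adapt his argument to this
situation.

\subsection{Preliminaries}

We identify a homogeneous polynomial of degree $e$ in $x_0,x_1$ with its
tensor of coefficients, which has one binary index for each position.
The following decomposition goes back to Hrube\v{s}, Wigderson and
Yehudayoff \cite{HWY11}.

\begin{fact}[{\cite[Lemmas 3.2 and 3.3]{Raz26}}]\label{hwy}
  A homogeneous polynomial of degree $e\ge2$ with a circuit of size $s$
  is a sum of at most $se^2$ tensors $\varphi\otimes\psi$. In each of
  them, $\varphi$ is a tensor on an interval $J\subseteq[e]$ with
  $e/3\le|J|\le2e/3$, and $\psi$ is a tensor on $[e]\setminus J$.
\end{fact}

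A \emph{placed tensor} is a tensor together with a point of $\R^2$ for
each index, called the \emph{site} of that index. Several indices may
share a site. A \emph{wire} from $y$ to $y'$ is the $2\times2$ identity
matrix with its two indices placed at $y$ and $y'$. For a finite set
$Y\subset\R^2$, let
$\delta(Y)=\sqrt{2\pi}\,\mathbb E\max_{y\in Y}\langle\zeta,y\rangle$,
where $\zeta$ is a standard Gaussian vector. If $Y$ lies on the unit
circle, then $\delta(Y)\le\sqrt{2\pi}\,\mathbb E\|\zeta\|=\pi$. We use
the pricing theorem in the form given in \cite[Section 4.3]{Raz26}.

\begin{theorem}[{Euclidean pricing \cite{OAIprice}, \cite[Theorem 2]{Raz26}}]\label{price}
  For every field $\K$ there is a function $H$, from placed tensors over
  $\K$ to $\{-\infty\}\cup\R_{\ge0}$, with the following properties.
  \begin{itemize}
  \item[(H1)] If $T$ and $U$ have disjoint sets of indices, then
    $H(T\otimes U)=H(T)+H(U)$.
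  \item[(H2)] Applying a linear map to the tensor product of all the
    factors at one site does not increase $H$. Discarding a
    one-dimensional factor does not change $H$.
  \item[(H3)] A wire from $y$ to $y'$ has price $H=\|y-y'\|$.
  \item[(H4)] If $T_1,\ldots,T_m$ have the same format and placement,
    with set of sites $Y$, then
    $H(\sum_jT_j)\le\max_jH(T_j)+\delta(Y)\log m$.
  \item[(H5)] For a fixed format and placement and any $b\in\R$, the set
    of $T$ with $H(T)\le b$ is Zariski closed.
  \end{itemize}
\end{theorem}

\subsection{The lower bound}

As in \cite{Raz26}, we place the positions on a circle and build each
term of Fact~\ref{hwy} from wires to two auxiliary sites. The new point
is that one auxiliary site can learn the whole first half of the
monomial, and so cancel the weights, while the price still drops.

\begin{lemma}\label{copy}
  Let $\K$ be an infinite field, and let
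  $T_\eps\in\K[\eps]\{x_0,x_1\}$ be homogeneous of degree $2r\ge2$ in
  $x_0,x_1$. Suppose that $T_0$ is a weighted copy polynomial and that,
  for each nonzero $\eps\in\K$, the polynomial $T_\eps$ has a circuit of
  size at most $s$. Then $4r^2s\ge2^{r/4000}$.
\end{lemma}

\begin{proof}
  Place position $j\in[2r]$ at $y_j=(\cos(\pi j/r),\sin(\pi j/r))$. Let
  $\beta_z$ be the weights of $T_0$. For $z,z'\in\{0,1\}^r$, define
  $U_\eps(z,z')=\beta_z^{-1}\,T_\eps(z,z')$. Then $U_0$ is the tensor
  product of the $r$ wires from $y_j$ to $y_{j+r}=-y_j$. So $H(U_0)=2r$.

  Now let $\eps\ne0$. By Fact~\ref{hwy}, $U_\eps$ is a sum of at most
  $4r^2s$ tensors of the form
  \[
    Q(z,z')=\beta_z^{-1}\,(\varphi\otimes\psi)(z,z').
  \]
  Fix one of them. One of the two sets $J$ and $[2r]\setminus J$
  contains at most half of $[r]$. Call it $V$, and name the factors so
  that $\varphi$ is the tensor on $V$. The sites of $V$ are consecutive
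  on the circle, and $2r/3\le|V|\le4r/3$. Hence
  $\sigma=\sum_{j\in V}y_j$ satisfies
  \[
    \|\sigma\|=\frac{\sin(\pi|V|/2r)}{\sin(\pi/2r)}
    \ge\frac{\sqrt3\,r}{\pi}>0.55\,r .
  \]
  Put $\eta=1/25$ and $y^*=\eta\,\sigma/\|\sigma\|$. Form the tensor
  product of the following wires:
  \begin{itemize}
  \item one from $y_j$ to the origin, for each $j\notin V$;
  \item one from $y_j$ to $y^*$, for each $j\in V$;
  \item one from $y^*$ to the origin, for each $j\in V\cap[r]$.
  \end{itemize}
  At $y^*$, apply the linear functional whose value on a basis vector is
  as follows. It is $0$ unless, for each $j\in V\cap[r]$, the two wires
  belonging to $j$ carry the same bit. In that case it is $\varphi$
  evaluated at the bits arriving from $V$. After this step, the wires at
  the origin carry all the bits outside $V$ and all the bits of $z$. At
  the origin, apply the functional with values $\beta_z^{-1}\psi$. The
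  resulting tensor is $Q$.

  We have
  $\|y_j-y^*\|=(1-2\langle y_j,y^*\rangle+\eta^2)^{1/2}
  \le1-\langle y_j,y^*\rangle+\eta^2/2$. So (H1)--(H3) give
  \begin{align*}
    H(Q)&\le(2r-|V|)+\sum_{j\in V}\|y_j-y^*\|+\frac{\eta r}2\\
    &\le2r-\eta\|\sigma\|+\frac{\eta^2|V|}2+\frac{\eta r}2
    \;\le\;2r-r\Bigl(0.05\,\eta-\frac23\eta^2\Bigr)
    \;\le\;2r-\frac r{1100}.
  \end{align*}
  By (H4), $H(U_\eps)\le2r-r/1100+\pi\log(4r^2s)$ for every $\eps\ne0$.
  Since $\K$ is infinite, (H5) gives the same bound for $U_0$. Thus
  $\log(4r^2s)\ge r/(1100\pi)\ge r/4000$.
\end{proof}

\section{Crossing patterns in set families}\label{crossing}

This section is purely combinatorial. The parameters $c,\kappa,L,k$ and
the coloring $\chi$ are as in Section~\ref{construction}, and $e<2^L$.
For $S\subseteq[e]$, let $n_a(S)$ be the number of positions of color
$a$ in $S$. For nonempty sets, $X<Y$ means $\max X<\min Y$.

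\begin{definition}
  A nonempty family $\cS$ of subsets of $[e]$ is \emph{exchangeable} if
  \begin{itemize}
  \item for each color $a$, the number $n_a(S)$ is the same for all
    $S\in\cS$; and
  \item for each $S\in\cS$ and $i\in S$, there is a $j\notin S$ with
    $(S\setminus\{i\})\cup\{j\}\in\cS$.
  \end{itemize}
\end{definition}

In particular all members of $\cS$ have the same size, and in the second
condition $\chi(j)=\chi(i)$.

\begin{definition}\label{pattern}
  Let $X_1<\cdots<X_c<Y_1<\cdots<Y_c$ be nonempty sets of positions, let
  $\Gamma_1,\ldots,\Gamma_c$ be pairwise disjoint sets of $\kappa$
  colors each, and let $S_0\in\cS$. Call a position \emph{pinned} if,
  for some $i$, its color is in $\Gamma_i$ and it lies outside
  $X_i\cup Y_i$. These data form a \emph{crossing pattern} in $\cS$ if
  the following holds. For every choice of bits $z_a$,
  $a\in\bigcup_i\Gamma_i$, some $S\in\cS$ agrees with $S_0$ on the
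  pinned positions and satisfies
  \[
    n_a(S\cap X_i)\equiv z_a\pmod2\qquad\mbox{for all $i$ and all }
    a\in\Gamma_i .
  \]
\end{definition}

Our aim is to show that an exchangeable family of large sets contains a
crossing pattern. The difficulty is that one exchange can alter which
other exchanges are available. The same phenomenon occurs for the
pseudo-cubes of learning theory \cite{BCDMY22}. We deal with it by
counting at all dyadic scales, in a way reminiscent of the block
contraction of Marcus and Tardos \cite{MT04}. We use two classical
results.

\begin{fact}[Sauer \cite{Sau72}, Shelah \cite{She72}]\label{sauer}
  If a subset of $\{0,1\}^\gamma$ has more than
  $\sum_{i<\kappa}\binom\gamma i$ elements, then it \emph{shatters} some
  $\kappa$ coordinates: its projection on them is all of
  $\{0,1\}^\kappa$.
\end{fact}

\begin{fact}[Capoyleas and Pach \cite{CP92}]\label{cp}
  Any set of more than $2(c-1)n$ pairs $(a,b)$ with $1\le a<b\le n$
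  contains $c$ pairs $(a_i,b_i)$ with $a_1<\cdots<a_c<b_1<\cdots<b_c$.
\end{fact}

\subsection{Rich links}

Fix an exchangeable family $\cS$, and assume $e>k$. Put
\[
  D=7c\kappa L,\qquad G=2^9c^2L^2,\qqu\gamma=2^{10}cL^2D ,
\]
so that $k=G\gamma$. Divide the colors into $G$ \emph{groups}, each of
$\gamma$ consecutive colors. Let $W$ be the least power of two with
$Wk\ge e$. Then $2\le W<2e/k$. For $h=1,2,4,\ldots,W$, divide $[Wk]$
into $W/h$ consecutive intervals of length $hk$. These are the
\emph{blocks of scale $h$}. Such a block has $h$ elements of each color.

Take blocks $A<B$ of the same scale and a group $g$. Let $X$ and $Y$ be
the sets of positions in $A\cap[e]$ and $B\cap[e]$ whose color is in
$g$. If both are nonempty, we call $(A,B,g)$ a \emph{link}, with
\emph{ends} $X,Y$. There are at most $(2W)^2G<16e^2/k<2^{2L}$ links.

Relative to a link, the \emph{fiber} of $S\in\cS$ consists of the
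members of $\cS$ that agree with $S$ outside $X\cup Y$. The \emph{parity
vector} of $S$ is
\[
  \pi(S)=\bigl(n_a(S\cap X)\bmod2\bigr)_{a\in g}\in\{0,1\}^\gamma .
\]
The link is \emph{rich at $S$} if at most a $2^{-D}$ fraction of the
fiber of $S$ has parity vector $\pi(S)$.

We say that $c$ links \emph{cross} if their groups are distinct and
their ends satisfy $X_1<\cdots<X_c<Y_1<\cdots<Y_c$. Call $S\in\cS$
\emph{bad} if some $c$ crossing links are all rich at $S$, and
\emph{good} otherwise.

\begin{lemma}\label{fewbad}
  If $\cS$ contains no crossing pattern, then at most $|\cS|/8$ of its
  members are bad.
\end{lemma}

\begin{proof}
  Fix $c$ crossing links, with groups $g_i$, ends $X_i,Y_i$ and parity
  vectors $\pi_i$. Let $\Omega$ be the set of $S\in\cS$ at which all of
  them are rich. We show that
  \begin{equation}\label{omega}
    |\Omega|\le c\,\gamma^{c\kappa}2^{-D}|\cS| .
  \end{equation}
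  Write $S\sim_iS'$ if $S$ and $S'$ agree outside
  $\bigcup_{j\ge i}(X_j\cup Y_j)$. Each class $\mathcal Z\subseteq\cS$
  of $\sim_i$ is a union of fibers of the $i$th link. By richness, any
  one value of $\pi_i$ is taken by at most $2^{-D}|\mathcal Z|$ members
  of $\Omega\cap\mathcal Z$.

  We define sets $\Omega=\Omega_c\supseteq\cdots\supseteq\Omega_0$ as
  follows. Suppose $\Omega_i$ is given. The classes $\mathcal Z$ of
  $\sim_i$ with $|\pi_i(\Omega_i\cap\mathcal Z)|\le\gamma^\kappa$
  together contain at most $\gamma^\kappa2^{-D}|\cS|$ members of
  $\Omega_i$. For each other class, Fact~\ref{sauer} shows that
  $\pi_i(\Omega_i\cap\mathcal Z)$ shatters some $\kappa$ colors of
  $g_i$. There are at most $\gamma^\kappa$ such sets of colors. So we
  can choose one of them, $\Gamma_i$, for which the union $\Omega_{i-1}$
  of the sets $\Omega_i\cap\mathcal Z$ that shatter $\Gamma_i$ satisfies
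  \[
    |\Omega_{i-1}|\ge\gamma^{-\kappa}|\Omega_i|-2^{-D}|\cS| .
  \]
  Hence $|\Omega_0|\ge\gamma^{-c\kappa}|\Omega|-c\,2^{-D}|\cS|$.

  Suppose (\ref{omega}) fails. Then there is an $S_0\in\Omega_0$. Let
  bits $z_a$ be given. For $i=1,\ldots,c$ in turn, the definition of
  $\Omega_{i-1}$ provides an $S_i\in\Omega_i$ such that
  $S_i\sim_iS_{i-1}$ and $\pi_i(S_i)$ equals $z$ on $\Gamma_i$. Later
  steps change nothing in $X_i$, so $S_c$ has all the required parities.
  It also agrees with $S_0$ outside $\bigcup_i(X_i\cup Y_i)$. Since the
  groups are distinct, this union contains no pinned position. We have
  found a crossing pattern, a contradiction. This proves (\ref{omega}).

  There are at most $2^{2cL}$ choices of $c$ links, and $\gamma<2^L$.
  So the fraction of bad sets is at most
  $2^{2cL}\cdot c\cdot2^{c\kappa L}\cdot2^{-D}\le1/8$.
\end{proof}

\subsection{Counting exchanges}

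A \emph{cell} is a pair $C=(A,B)$ of blocks of the same scale, with
$A=B$ or $A<B$. If the scale is less than $W$, the \emph{parent} $C^+$
is the cell of twice the scale whose blocks contain $A$ and $B$. A cell
has at most four children. The cell $(A,B)$ is \emph{heavy at $S$} if
$A=B$, or if at least $c$ of the links $(A,B,g)$ are rich at $S$. Let
$\cK_C$ be the set of good $S$ at which $C$ is heavy.

\begin{lemma}\label{heavy}
  Let $S$ be good. At most $2cW/h$ cells of scale $h$ are heavy at $S$,
  and no cell $(A,B)$ of scale $1$ with $A<B$ is heavy at $S$.
\end{lemma}

\begin{proof}
  Suppose there were heavy cells $(A_i,B_i)$ with
  $A_1<\cdots<A_c<B_1<\cdots<B_c$. We could then choose greedily a rich
  link in each, with distinct groups, and $S$ would be bad. By
  Fact~\ref{cp}, at most $2(c-1)W/h$ heavy cells of scale $h$ have
  $A<B$. Another $W/h$ have $A=B$.

  In a block of scale $1$ the colors appear in increasing order. So any
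  $c$ links of a cell of scale $1$ cross, and they cannot all be rich at
  a good set.
\end{proof}

Let $m$ be the common size of the members of $\cS$, and suppose $m\ge1$.
We define a graph on $\cS$. For each set $R$ of size $m-1$, list the
positions $j_1<\cdots<j_p$ outside $R$ for which $R\cup\{j_i\}\in\cS$.
They all have the same color, and $p\ne1$ by exchangeability. For
$1\le i<p$, join $R\cup\{j_i\}$ to $R\cup\{j_{i+1}\}$ by an edge. The
\emph{color} of this edge is $\chi(j_i)$. The edge \emph{lies in} the
cell $(A,B)$ if $j_i\in A$ and $j_{i+1}\in B$.

Since $p-1\ge p/2$ for $p\ge2$, the graph has at least $m|\cS|/2$ edges.
For each $S\in\cS$ and $j\in S$, at most two edges at $S$ remove $j$
from $S$. Consequently every degree is at most $2m$, and
\begin{equation}\label{deg}
  \mbox{at most $4h$ edges at $S$ have a given color and lie in a given
  cell of scale $h$.}
\end{equation}

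Consider an edge with two good endpoints. It lies in exactly one cell of
each scale. The cell of scale $W$ has $A=B$ and is heavy at both
endpoints. The cell of scale $1$ has $A<B$, because the two positions
have the same color, and so it is heavy at neither endpoint. We
\emph{charge} the edge to the largest of its cells that fails to be
heavy at one of the endpoints. If the edge is charged to $C=(A,B)$, then
$A<B$ and both endpoints belong to $\cK_{C^+}$.

\begin{lemma}\label{charge}
  At most $4h(c\gamma+2GD)\,|\cK_{C^+}|$ edges are charged to a cell $C$
  of scale $h<W$.
\end{lemma}

\begin{proof}
  Each edge charged to $C=(A,B)$ belongs to the link $(A,B,g)$, where
  $g$ is the group of its color. We count two kinds of edges.

  First consider the edges whose link is rich at both endpoints. One
  endpoint $S\in\cK_{C^+}$ has fewer than $c$ rich links in $C$, so the
  color of the edge is one of at most $c\gamma$ colors determined by
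  $S$. By (\ref{deg}), there are at most $4hc\gamma\,|\cK_{C^+}|$ such
  edges.

  For the remaining edges, fix a link of $C$ and one of its fibers. Call
  a parity vector \emph{popular} if it is taken by more than a $2^{-D}$
  fraction of the fiber. Let $U\subseteq\{0,1\}^\gamma$ consist of the
  popular vectors and their neighbors in the cube. Then
  $|U|\le2^D(\gamma+1)\le2^{2D}$. A nonempty subset of the cube in which
  every point has at least $b$ neighbors has at least $2^b$ points, as
  one sees by splitting on a coordinate and using induction. So, by
  repeatedly removing a point of least degree, we can order $U$ so that
  each point has at most $2D$ later neighbors.

  The endpoints of an edge of color $a$ in this link lie in the same
  fiber, and their parity vectors differ exactly in coordinate $a$. If
  the link is not rich at some endpoint, then that endpoint has a
  popular vector, and both vectors are in $U$. Assign the edge to the
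  endpoint whose vector comes first. For each link, a set
  $S\in\cK_{C^+}$ is assigned edges of at most $2D$ colors. By
  (\ref{deg}), and since $C$ has at most $G$ links, there are at most
  $8hGD\,|\cK_{C^+}|$ edges of this kind.
\end{proof}

We now put these estimates together.

\begin{theorem}\label{comb}
  Let $e<2^L$, and let $\cS$ be an exchangeable family of $m$-element
  subsets of $[e]$ that contains no crossing pattern. Then
  $m\le e/(2L)$.
\end{theorem}

\begin{proof}
  If $e\le k$, all positions have different colors, so no exchange is
  possible and $m=0$. Assume $e>k$ and $m\ge1$. By Lemma~\ref{fewbad},
  the number of edges with two good endpoints is at least
  $m|\cS|/2-2m|\cS|/8=m|\cS|/4$.

  Fix a scale $h<W$. Lemma~\ref{heavy}, applied at scale $2h$, shows
  that the sum of $|\cK_{C^+}|$ over the cells $C$ of scale $h$ is at
  most $4(cW/h)|\cS|$. By Lemma~\ref{charge}, at most
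  $16cW(c\gamma+2GD)|\cS|$ edges are charged at this scale. There are
  $\log W\le L$ scales to consider, and $W<2e/(G\gamma)$. Hence
  \[
    m\le64\,cLW(c\gamma+2GD)
    \le128\,cLe\Bigl(\frac cG+\frac{2D}\gamma\Bigr)
    =\frac{128\,cLe}{2^8cL^2}=\frac e{2L}.\qedhere
  \]
\end{proof}

\section{Proof of the main lemma}\label{concproof}

Let $f$, $s$ and $e$ be as in Lemma~\ref{conc}. The case $e=0$ is
trivial, so let $e\ge1$. A shift is invertible, so some $\alpha_S$ in
(\ref{shift}) is nonzero. Give the positions and sets the weights
\[
  \omega(j)=(e+1)^k+(e+1)^{\chi(j)-1},\qquad
  \omega(S)=\sum_{j\in S}\omega(j).
\]
The digits of $\omega(S)$ in base $e+1$ are $|S|,n_k(S),\ldots,n_1(S)$.
Let $\omega_0$ be the least weight of a set with $\alpha_S\ne0$, and put
\[
  \cS=\{S\subseteq[e]:\ \alpha_S\ne0,\ \omega(S)=\omega_0\}.
\]
All members of $\cS$ have the same number of positions of each color.
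Their common size $m$ is the least size of a set with $\alpha_S\ne0$. By
Theorem~\ref{comb}, the next two claims imply $m\le e/(2L)$, which is
the assertion of Lemma~\ref{conc}.

\begin{claim}
  The family $\cS$ is exchangeable.
\end{claim}

\begin{proof}
  Let $i\in S\in\cS$, and put $R=S\setminus\{i\}$ and $a=\chi(i)$. On
  the left side of (\ref{shift}), the operator $\partial/\partial v_a$
  has the same effect as $\sum_{j:\chi(j)=a}\partial/\partial u_j$.
  Comparing the coefficients of $\prod_{j\in R}u_j$ gives, in any
  characteristic,
  \[
    \frac{\partial\alpha_R}{\partial v_a}
    =\sum_{j\notin R,\ \chi(j)=a}\alpha_{R\cup\{j\}} .
  \]
  Since $|R|<m$, the polynomial $\alpha_R$ is zero. The term $j=i$ on
  the right is nonzero, so some other term is nonzero too. Its set
  $R\cup\{j\}$ has weight $\omega_0$ and hence belongs to $\cS$.
\end{proof}

\begin{claim}
  The family $\cS$ contains no crossing pattern.
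\end{claim}

\begin{proof}
  Suppose that $X_i,Y_i,\Gamma_i,S_0$ form a crossing pattern. Put
  $r=c\kappa$. Let $\K=\F(v_1,\ldots,v_k,\lambda_1,\ldots,\lambda_e)$,
  where the $\lambda_j$ are new indeterminates. Call $S\subseteq[e]$
  \emph{admissible} if it agrees with $S_0$ on the pinned positions.

  To each $S$ we associate a monomial $\out(S)$ of degree $2r$. It has
  one segment of $\kappa$ letters for each of
  $X_1,\ldots,X_c,Y_1,\ldots,Y_c$, in this order. As $a$ runs through
  $\Gamma_i$ in increasing order, the segments for $X_i$ and $Y_i$
  record, respectively, the bits
  \[
    n_a(S\cap X_i)\bmod2\qquad\mbox{and}\qquad
    \bigl(n_a(S\cap Y_i)+n_a(S_0\cap(X_i\cup Y_i))\bigr)\bmod2 .
  \]
  Define
  \[
    T_\eps=\sum_{\substack{S\text{ admissible}\\ \alpha_S\ne0}}
    \eps^{\omega(S)-\omega_0}\,\alpha_S
    \Bigl(\prod_{j\in S}\lambda_j\Bigr)\out(S)
    \ \in\ \K[\eps]\{x_0,x_1\}.
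  \]

  We first check that $T_0$ is a weighted copy polynomial. Only
  admissible members of $\cS$ contribute to it. For such an $S$ and
  $a\in\Gamma_i$, we have $n_a(S)=n_a(S_0)$, and $S$ agrees with $S_0$
  on the positions of color $a$ outside $X_i\cup Y_i$. Therefore
  \[
    n_a(S\cap X_i)+n_a(S\cap Y_i)=n_a(S_0\cap(X_i\cup Y_i)),
  \]
  and the two halves of $\out(S)$ are equal. By
  Definition~\ref{pattern}, every monomial $x_zx_z$ with $z\in\{0,1\}^r$
  arises from some such $S$. Its coefficient in $T_0$ is nonzero,
  because different sets contribute different monomials in the
  $\lambda_j$.

  Next, for $\eps\in\K\setminus\{0\}$, we compute $T_\eps$ with a
  substitution automaton. A state consists of a counter in
  $\{0,\ldots,e\}$ and a register of $\kappa$ bits. When the counter
  moves from $j-1$ to $j$, the automaton guesses whether $j\in S$, and
  outputs the following scalar:
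  \begin{center}
  \begin{tabular}{c|cc}
    letter read & guess $j\notin S$ & guess $j\in S$\\ \hline
    $x_0$ & $1$ & $0$\\
    $x_1$ & $v_{\chi(j)}$ & $\lambda_j\eps^{\omega(j)}$
  \end{tabular}
  \end{center}
  At a pinned position, only the guess that agrees with $S_0$ is
  allowed. If the guess is $j\in S$, where $j\in X_i\cup Y_i$ and
  $\chi(j)\in\Gamma_i$, then the register bit for $\chi(j)$ is flipped.
  If $j$ is the last position of some $X_i$ or $Y_i$, the automaton then
  multiplies its output by the corresponding segment of $\out(S)$ and
  clears the register. One register suffices, because these $2c$ sets
  follow one another. Finally, the outputs for $j=1$ are multiplied by
  $\eps^{-\omega_0}$.

  Consider the runs from counter $0$ to counter $e$ that begin and end
  with a clear register. By (\ref{shift}), the runs that guess a given
  admissible $S$ contribute exactly the term of $S$ in $T_\eps$. So
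  $T_\eps$ is an entry of the output of $f$ on this automaton.

  The automaton has at most $2^{L+\kappa}$ states. Each entry of its
  matrices is a sum of at most two scalar multiples of monomials of
  degree at most $\kappa$, and so has a circuit of size
  $4\kappa+3\le5\kappa$. By Lemma~\ref{subst} and the hypothesis
  $2^{3L}s\le2^\kappa$, the polynomial $T_\eps$ has a circuit of size at
  most $10\kappa\,2^{3L+3\kappa}s\le10\kappa\,2^{4\kappa}$. Now
  Lemma~\ref{copy}, with $c=2^{16}$ and $\kappa^3\le4^\kappa$, gives
  \[
    2^{16\kappa}\le2^{c\kappa/4000}
    \le40\,c^2\kappa^3\,2^{4\kappa}\le2^{38+6\kappa}.
  \]
  This is false for $\kappa\ge4$.
\end{proof}

This completes the proof of Lemma~\ref{conc}, and with it the proof of
Theorem~\ref{main}.

\begin{thebibliography}{BCDMY22}

\bibitem[AF22]{AF22} R.~Andrews and M.~A.~Forbes. Ideals, determinants,
  and straightening: proving and using lower bounds for polynomial
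  ideals. In \emph{Proc.\ STOC}, 2022.

\bibitem[AJMR19]{AJMR19} V.~Arvind, P.~S.~Joglekar, P.~Mukhopadhyay and
  S.~Raja. Randomized polynomial-time identity testing for
  noncommutative circuits. \emph{Theory of Computing} 15, 2019.

\bibitem[AMS08]{AMS08} V.~Arvind, P.~Mukhopadhyay and S.~Srinivasan. New
  results on noncommutative and commutative polynomial identity testing.
  arXiv:0801.0514, 2008.

\bibitem[ASS13]{ASS13} M.~Agrawal, C.~Saha and N.~Saxena.
  Quasi-polynomial hitting-set for set-depth-$\Delta$ formulas. In
  \emph{Proc.\ STOC}, 2013.

\bibitem[BCDMY22]{BCDMY22} N.~Brukhim, D.~Carmon, I.~Dinur, S.~Moran and
  A.~Yehudayoff. A characterization of multiclass learnability. In
  \emph{Proc.\ FOCS}, 2022.

\bibitem[BLM+26]{BLM26} S.~Bhardwaj, F.~Lakhani, P.~Mukhopadhyay,
  R.~Saptharishi, P.~Shastri and A.~K.~Sinhababu. Hitting sets from
  derivations: Waring rank and noncommutative ABPs. arXiv:2609.34436,
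  2026.

\bibitem[BW05]{BW05} A.~Bogdanov and H.~Wee. More on noncommutative
  polynomial identity testing. In \emph{Proc.\ CCC}, 2005.

\bibitem[CILM18]{CILM18} M.~L.~Carmosino, R.~Impagliazzo, S.~Lovett and
  I.~Mihajlin. Hardness amplification for non-commutative arithmetic
  circuits. In \emph{Proc.\ CCC}, 2018.

\bibitem[CP92]{CP92} V.~Capoyleas and J.~Pach. A Tur\'an-type theorem on
  chords of a convex polygon. \emph{J.\ Combin.\ Theory Ser.\ B}
  56:9--15, 1992.

\bibitem[FS13]{FS13} M.~A.~Forbes and A.~Shpilka. Quasipolynomial-time
  identity testing of non-commutative and read-once oblivious algebraic
  branching programs. In \emph{Proc.\ FOCS}, 2013.

\bibitem[HWY11]{HWY11} P.~Hrube\v{s}, A.~Wigderson and A.~Yehudayoff.
  Non-commutative circuits and the sum-of-squares problem.
  \emph{J.\ Amer.\ Math.\ Soc.} 24:871--898, 2011.

\bibitem[KI04]{KI04} V.~Kabanets and R.~Impagliazzo. Derandomizing
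  polynomial identity tests means proving circuit lower bounds.
  \emph{Computational Complexity} 13:1--46, 2004.

\bibitem[Liu26]{Liu26} Y.~Liu. Sharp exponential circuit lower bounds
  for the noncommutative permanent and determinant. Preprint, 2026, as
  cited in \cite{Raz26}.

\bibitem[LM26]{LM26} F.~Lakhani and P.~Mukhopadhyay. Hitting point for
  sparse noncommutative polynomials. ECCC TR26-120, 2026.

\bibitem[Lu26]{Lu26} Z.~Lu. Explicit matrix hitting points for
  noncommutative algebraic branching programs. arXiv:2610.37677, 2026.

\bibitem[MT04]{MT04} A.~Marcus and G.~Tardos. Excluded permutation
  matrices and the Stanley--Wilf conjecture. \emph{J.\ Combin.\ Theory
  Ser.\ A} 107:153--160, 2004.

\bibitem[N91]{N91} N.~Nisan. Lower bounds for non-commutative
  computation. In \emph{Proc.\ STOC}, 1991.

\bibitem[OAI-1]{OAIzero} OpenAI. One rational matrix hitting point for
  noncommutative formulas. Preprint, September 2026.

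\bibitem[OAI-2]{OAIpos} OpenAI. Uniform matrix hitting points in every
  positive characteristic. Preprint, October 2026.

\bibitem[OAI-3]{OAIprice} OpenAI. Two manuscripts of November 2026. The
  pricing theorem is Theorem~1.1 of the one cited as OAI26a in
  \cite{Raz26}, and Theorem~3.1 of the one cited there as OAI26b.

\bibitem[Raz26]{Raz26} R.~Raz. Exponential lower bounds for
  non-commutative circuits. arXiv:2612.06725, 2026.

\bibitem[RS05]{RS05} R.~Raz and A.~Shpilka. Deterministic polynomial
  identity testing in non-commutative models. \emph{Computational
  Complexity} 14:1--19, 2005.

\bibitem[Sau72]{Sau72} N.~Sauer. On the density of families of sets.
  \emph{J.\ Combin.\ Theory Ser.\ A} 13:145--147, 1972.

\bibitem[She72]{She72} S.~Shelah. A combinatorial problem; stability and
  order for models and theories in infinitary languages. \emph{Pacific
  J.\ Math.} 41:247--261, 1972.

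\bibitem[ST17]{ST17} R.~Saptharishi and A.~Tengse. Quasi-polynomial
  hitting sets for circuits with restricted parse trees.
  arXiv:1709.03068, 2017.

\end{thebibliography}

\end{document}
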